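\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cat}[1]{\mathbf{#1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Set}{\cat{Set}}
\newcommand{\Cat}{\cat{Cat}}
\newcommand{\Mc}{\cat{Multicat}}
\newcommand{\Alg}{\cat{Alg}}
\newcommand{\Flag}{\cat{Flag}}
\newcommand{\Sl}{\cat{Slice}}
\newcommand{\Rep}{\cat{Rep}}
\newcommand{\Coh}{\cat{Coh}}
\newcommand{\OpSet}{\cat{OpSet}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\gap}{\mathord{?}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
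\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\roman{enumi})}

\begin{document}

\title{Weak $n$-categories: comparing the opetopic and Segal definitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that opetopic $n$-categories, with their equivalences inverted, form the $\infty$-category of weak $n$-categories defined by complete $n$-fold Segal spaces. More generally, for every symmetric multicategory $Q$, the $n$-coherent $Q$-algebras of Baez and Dolan model the $Q$-algebras in weak $n$-categories. This holds for every finite $n$, and for $n=\omega$ with a coinductive definition of universality. It applies to the original opetopes and to those of Cheng, Hermida--Makkai--Power and Leinster. Cheng's comparison of opetopic foundations is thereby extended from the shapes of cells to the higher categories built from them.
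\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

An opetopic definition of weak $n$-category is made in two steps. The first produces the shapes of cells, the opetopes, by repeatedly slicing a symmetric multicategory. The second singles out the universal cells of an opetopic set, and asks for enough of them to serve as composites. The definition is due to Baez and Dolan \cite{bd}, with variants in \cite{hmp} and \cite{lei}. Here we compare it with the definition by complete $n$-fold Segal spaces, which is known to agree with the other standard homotopical definitions (\cite{bsp}, \cite{hau}).

The first step is well understood. Cheng (\cite{che1}, \cite{che2}) modified the Baez--Dolan slice so that permuted copies of an arrow become isomorphic objects. To each \emph{tidy} symmetric multicategory $Q$ she attached a cartesian monad $\zeta(Q)$, and she proved that
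\[\zeta(Q^+)\cong\zeta(Q)',\]
where the right-hand side is Leinster's free operad monad. With \cite{che1}, this shows that the three theories have the same opetopes. Slicing has since been recast in terms of polynomial monads \cite{kjbm}, and tidiness can be avoided in this step by working over groupoids (\cite{web}, \cite{koc}).

Much less is known about the second step. Baez and Dolan examine the cases $n=0,1$, and Cheng \cite{che3} shows that opetopic $2$-categories are bicategories. We know of no comparison with a non-opetopic definition for any $n\geq3$. Recent work using opetopic higher categories takes such a comparison as a hypothesis \cite[\S2.4]{pen}.

We carry out the comparison in all dimensions. Baez and Dolan define a category $\Coh_n(Q)$ of `$n$-coherent $Q$-algebras'; opetopic $n$-categories are the case $Q=I$, the multicategory with one object and one arrow. Write $W$ for the maps which are essentially surjective in every dimension, and $n\Cat$ for the $\infty$-category of weak $n$-categories in the Segal sense. Our main result (Theorems~\ref{main} and~\ref{mainomega}) is an equivalence of $\infty$-categories
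\[\Coh_n(Q)[W^{-1}]\simeq\Alg_Q(n\Cat),\qquad 0\leq n\leq\omega.\]
With the original slice there is no hypothesis on $Q$. The same equivalence holds with Cheng's slice when $Q$ is tidy. So the two slices give the same theory of $n$-categories, although their opetopes differ.

In Section~\ref{multi} we show that an algebra for $Q$ in enriched categories, with a chosen set of objects, is the same as a `representable' algebra for a slice. The idea goes back to Baez and Dolan and to Hermida \cite{her}. Our proof uses the description of $\infty$-operads by Chu and Haugseng \cite{ch}, and Lurie's straightening theorem.

In Section~\ref{finite} we iterate this correspondence, trading one categorical dimension for one slice each time. A punctured niche turns out to be balanced exactly when a certain functor is an equivalence. This is the principle proposed by Cheng in \cite{che4}, and checked there for $n\leq2$.

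In Section~\ref{omega} we treat $n=\omega$, where the induction has no starting point and is replaced by an initial algebra argument. Baez and Dolan give no definition in this case, so we adapt theirs. The Segal counterpart is the coinductively complete $(\infty,\infty)$-categories studied in \cite{orw}. Other opetopic definitions of $\omega$-category have been given by Makkai \cite{mak} and by Palm, and a coinductive one by Finster; we do not compare ours with these.

In Section~\ref{cors} we draw some consequences, including the homotopy hypothesis for opetopic groupoids. A related statement, for opetopic types in an extension of type theory, is proved in \cite{fas}. Two longer proofs are placed in appendices.

\subsubsection*{Terminology}

\begin{enumerate}
\item `Multicategory' means small symmetric multicategory, with a set $o(Q)$ of objects. These form an ordinary category $\Mc$.
\item `$\infty$-category' means $(\infty,1)$-category. We write $\Sp$ for the $\infty$-category of spaces and $\Cat_\infty$ for that of $\infty$-categories. Our references are \cite{htt} and \cite{ha}. Subcategories need not be full, and localisations of large categories are formed in a larger universe.
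\item A map of spaces is called surjective if it is surjective on components.
\item We say that a category with a class of equivalences \emph{models} the $\infty$-category obtained by inverting them.
\end{enumerate}

\section{The theory of multicategories}\label{multi}

In this section we describe the algebras for a slice multicategory, and pick out those which come from algebras for the multicategory being sliced.

\subsection{Slicing a symmetric multicategory}

For a set $S$, let $\Op_S$ be the multicategory whose algebras in sets are the multicategories with object-set $S$. Its objects are the profiles $(s_1,\ldots,s_r;s)$. Its arrows are planar trees with edges labelled in $S$, and with numbered nodes and leaves.

The \emph{original slice} of $Q$ \cite{bd} is the multicategory of elements of the $\Op_{o(Q)}$-algebra $Q$. So its objects are the arrows of $Q$, and an arrow $(f_1,\ldots,f_m)\to f$ is a tree along which the $f_j$ compose to $f$. Its unary arrows are the permutations $f\to f\sigma$.

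Call $Q$ \emph{freely symmetric} if $f\sigma=f$ implies $\sigma=1$. In this case there is at most one unary arrow between any two objects of the original slice. Identifying objects along these arrows gives the \emph{reduced slice}, which is again freely symmetric \cite{che1}. The quotient map is natural in $Q$, surjective on objects, and full and faithful. Up to equivalence, Cheng's tidy multicategories are the freely symmetric ones and her slice is the reduced slice. By \cite{che1} and \cite{che2}, it produces the opetopes of \cite{hmp} and \cite{lei}.

We fix one of the two conventions and write $Q^+$ for the slice. \emph{Everything below holds in both.} In the reduced convention all multicategories are assumed freely symmetric.

Given a set $S$ over $o(Q)$, the pullback $Q_S$ has object-set $S$, and its arrows are written
\[q(x)\to y.\]
Here $q\in Q(c_1,\ldots,c_r;c)$, the list $x=(x_1,\ldots,x_r)$ has $x_i\in S$ over $c_i$, and $y\in S$ lies over $c$. Such an arrow is called a \emph{frame}, and $q(x)$ is its \emph{niche}. We write $Q_S^+$ for $(Q_S)^+$. Its objects are the frames. In the reduced convention, frames and niches are taken up to permutation.

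\subsection{Weak $n$-categories}

Let $\Theta$ be a small category with a terminal object $*$. Let $V$ be a full subcategory of $\Fun(\Theta^{\op},\Sp)$, closed under equivalences and finite products. For $v\in V$ we call $|v|=v(*)$ the space of objects of $v$.

\begin{definition}
$\Cat(V)$ is the full subcategory of $\Fun((\Delta\times\Theta)^{\op},\Sp)$ on those $C$ such that
\begin{enumerate}
\item each $C(-,\theta)$ is a Segal space, and $C(-,*)$ is complete;
\item $C([0],-)$ is constant;
\item for all $x,y\in|C|$, the fibre $C(x,y)$ of $C([1],-)$ over $(x,y)$ lies in $V$.
\end{enumerate}
\end{definition}

This construction can be iterated. Starting with $\Theta$ trivial, put
\[0\Cat=\Set,\qquad (n+1)\Cat=\Cat(n\Cat).\]
Starting from $\Sp$ instead of $\Set$ gives $(\infty,n)\Cat$, the complete $n$-fold Segal spaces. We will use the following description.

\begin{lemma}\label{diagrams}
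$\Cat(V)$ is equivalent to the full subcategory of $\Fun(\Theta^{\op},\Cat_\infty)$ on those diagrams $(C_\theta)$ for which each $C_*\to C_\theta$ is essentially surjective and each presheaf $\theta\mapsto\Map_{C_\theta}(x,y)$, for $x,y\in C_*$, lies in $V$. This presheaf is $C(x,y)$, and $|C|$ is the core $C_*^\simeq$.
\end{lemma}

\begin{proof}
Completion identifies Segal spaces with $\infty$-categories equipped with an essentially surjective functor from a space \cite{af}. So conditions i) and ii) describe a diagram $(C_\theta)$ with an essentially surjective map from the constant diagram at $C_*^\simeq$. As $*$ is initial in $\Theta^{\op}$, this map is determined by the diagram. Completion does not change mapping spaces, so iii) translates as stated.
\end{proof}

In particular, a map in $\Cat(V)$ is an equivalence if and only if it is surjective on spaces of objects and an equivalence on homs. A \emph{morphism} of $C$ is an object of some $C(x,y)$, and it is called an equivalence if it is one in $C_*$.

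\subsection{Algebras for a slice}

Let $Q^\otimes$ be the category of operators of $Q$, whose objects are the finite lists of objects of $Q$. A \emph{$Q$-algebra in $V$} is a functor $B:Q^\otimes\to V$ for which the projections give $B(c_1,\ldots,c_r)\simeq\prod B(c_i)$. These form an $\infty$-category $\Alg_Q(V)$. Letting $Q$ vary gives a cartesian fibration $\Alg(V)\to\Mc$.

A \emph{flag} on $(Q,B)$ is a set $S$ with a surjection
\[S\lra\coprod_{c\in o(Q)}|B(c)|,\qquad s\longmapsto\bar s.\]
Write $\Flag(V)$ for the $\infty$-category of flagged algebras. Write $\Sl(V)$ for the $\infty$-category of triples $(Q,S,A)$, where $S$ is a set over $o(Q)$ and $A$ is a $Q_S^+$-algebra in $V$. It is the pullback of $\Alg(V)$ along $(Q,S)\mapsto Q_S^+$.

We need one known result about $\infty$-operads.

\begin{theorem}[\cite{ch}, \cite{hm}]\label{operads}
The total $\infty$-category of the fibration $S\mapsto\Alg_{\Op_S}(\Sp)$ is equivalent, over $\Set$, to the $\infty$-category of $\infty$-operads $\cO$ equipped with a surjection from a set $S$ to their space of objects. The values of the algebra are the spaces of operations of $\cO$ between elements of $S$, and trees act by composition. A multicategory $P$, regarded as an algebra in sets, corresponds naturally to $P^\otimes$ with $S=o(P)$.
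\end{theorem}

In more detail, \cite[\S5.1]{ch} identifies these algebras with the dendroidal Segal spaces whose space of objects is $S$. Completion is fully faithful and essentially surjective \cite[\S3]{ch}, so such a space is recovered from its completion by pulling back to $S$. Finally, complete dendroidal Segal spaces are equivalent to $\infty$-operads, with $\cO$ corresponding to $T\mapsto\Map(T^\otimes,\cO)$ \cite{hm}.

\begin{proposition}\label{slice}
$\Sl(\Sp)$ is equivalent to the $\infty$-category of the following data: a multicategory $Q$, a map of $\infty$-operads $\cO\to Q^\otimes$, and a map $S\to\coprod_{c\in o(Q)}\cO_c^\simeq$ from a set, which meets every equivalence class of objects of $\cO$. The space $A(q(x)\to y)$ is the space of operations from $x$ to $y$ lying over $q$.
\end{proposition}

\begin{proof}
The two slices have naturally equivalent categories of operators, so we may use the original one. If $P$ has object-set $S$, then $(P^+)^\otimes\to\Op_S^\otimes$ is the left fibration classified by $P$. Regarding space-valued functors as left fibrations, composition with it gives an equivalence
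\begin{equation}\label{over}
\Alg_{P^+}(\Sp)\simeq\Alg_{\Op_S}(\Sp)_{/P},
\end{equation}
natural in $P$; the condition on products is checked fibrewise over $P$.

Now $Q_S\to Q$ is the cartesian lift of $S\to o(Q)$. Hence $\Sl(\Sp)$ consists of those arrows in the total $\infty$-category of Theorem~\ref{operads} whose target is an algebra in sets. By that theorem, such an arrow is a map $\cO\to Q^\otimes$ together with maps from $S$ to $o(Q)$ and to the objects of $\cO$, and a homotopy between their images in $Q^\otimes$. The two maps and the homotopy amount to a map $S\to\coprod_c\cO_c^\simeq$.
\end{proof}

\subsection{Relationship between slicing and enrichment}

Let $(Q,S,A)\in\Sl(V)$. An \emph{element} of $A$ in a frame $\varphi$ is a point of $|A(\varphi)|$. The operations of $Q_S^+$ allow us to compose elements like arrows of a multicategory.

\begin{definition}
An element $u$ in the frame $q(x)\to y$ is \emph{representing} if
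\[-\circ u:A(1(y)\to z)\lra A(q(x)\to z)\]
is an equivalence in $V$ for every $z\in S$ over the target of $q$. We call $A$ \emph{representable} if it has a family of representing elements which is closed under the operations of $Q_S^+$ and has a member in every niche. Write $\Rep(V)\subset\Sl(V)$ for the subcategory of representable objects and maps preserving representing elements.
\end{definition}

\begin{proposition}\label{rep}
There is an equivalence
\[\Gamma:\Flag(\Cat(V))\stackrel{\sim}{\lra}\Rep(V),\]
leaving $Q$ and $S$ unchanged, with the following properties. Let $A=\Gamma(B,S)$ and $q\in Q(c_1,\ldots,c_r;c)$.
\begin{enumerate}
\item $A(q(x)\to y)\simeq B(c)(q(\bar x),\bar y)$, naturally. The representing elements are the equivalences, and they are closed under the operations of $Q_S^+$.
\item Let $u$ be a representing element in $q(x)\to y$, and let $x'$ be obtained from $x$ by replacing $x_i$ with $x_i'$. Then
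\[u\circ_i-:A(1(x_i')\to x_i)\lra A(q(x')\to y)\]
is an equivalence if and only if $q(\bar x_1,\ldots,-,\ldots,\bar x_r):B(c_i)\to B(c)$ is an equivalence on the hom from $\bar x_i'$ to $\bar x_i$.
\item A map between representable objects lies in $\Rep(V)$ as soon as it sends some representing element in each niche to a representing element.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{apa}. Informally, $A$ is a $V$-enriched multicategory over $Q$, and the target of a representing element in the niche $q(x)$ is the value of the operation $q$ at $x$. Closure under composition is what makes these values coherently associative.

\section{The theory of opetopic $n$-categories}\label{finite}

We now recall the opetopic definition, and compare it with the Segal one by applying Proposition~\ref{rep} once in each dimension.

\subsection{Opetopic sets}

A \emph{$Q$-opetopic set} $X$ \cite{bd} consists of a set $X(0)$ over $o(Q)$ and a $Q^+_{X(0)}$-opetopic set $X'$. So it is a sequence of sets $X(k)$ over $o(Q_k)$, where
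\[Q_0=Q,\qquad Q_{k+1}=(Q_k)^+_{X(k)}.\]
A map $(Q,X)\to(P,Y)$ consists of a map $Q\to P$ and functions $X(k)\to Y(k)$, each lying over the map $Q_k\to P_k$ induced by the preceding data. This gives a category $\OpSet$ over $\Mc$.

The elements of $X(k)$ are the \emph{$k$-cells}. For $k\geq1$ a $k$-cell lies over a frame, and we write $\alpha:q(x)\to y$. Here $q$ is an arrow of $Q_{k-1}$, and the \emph{source faces} $x_i$ and \emph{target} $y$ are $(k-1)$-cells. We say that $\alpha$ \emph{occupies} the $k$-niche $q(x)$.

A \emph{punctured $k$-niche} $p=q(x_1,\ldots,\gap,\ldots,x_r)$ is a $k$-niche with one face, say the $i$th, left out. A \emph{possible face} for $p$ is a $(k-1)$-cell over the $i$th source object of $q$, and a \emph{possible target} is one over the target of $q$. A cell \emph{extends} $p$ if its niche is obtained by filling the gap.

A $k$-cell $\alpha:q(x)\to y$ gives rise to two kinds of punctured $(k+1)$-niche, each a binary composite with one face missing:
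\begin{itemize}
\item $\gap_z\circ\alpha$, with a gap for a cell $1(y)\to z$;
\item $\alpha\circ_i\gap_{x_i'}$, with a gap for a cell $1(x_i')\to x_i$.
\end{itemize}
In the original convention the two faces can be listed in either order, and all conditions are imposed on both listings.

Suppose that $B$ is a $Q_{k-1}$-algebra and that we have a map $X(k-1)\to\coprod|B(c)|$ over $o(Q_{k-1})$. Then the punctured $k$-niche $p$ \emph{acts} on $B$ by
\[F_p=q(\bar x_1,\ldots,-,\ldots,\bar x_r):B(c_i)\lra B(c).\]
Thus, one dimension up, $\gap_z\circ\alpha$ acts by $-\circ\bar\alpha$ and $\alpha\circ_i\gap_{x_i'}$ acts by $\bar\alpha\circ_i-$.

\subsection{Universality}

Fix a finite $n$. The following is a definition by descending induction on $k$.

\begin{definition}\label{univ}
A $k$-cell $\alpha$, with $k\geq1$, is \emph{universal} if either $k>n$ and $\alpha$ is the only occupant of its niche, or $k\leq n$ and every $\gap_z\circ\alpha$ is balanced.

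A punctured $k$-niche $p$, with gap in place $i$, is \emph{balanced} if either $k>n+2$, or
\begin{itemize}
\item[(B1)] every possible target is the target of a universal cell extending $p$, and
\item[(B2)] for every universal cell $u$ extending $p$, every $u\circ_i\gap_{x_i'}$ is balanced.
\end{itemize}
\end{definition}

This is Cheng's definition \cite{che3} in the language of \cite{bd}; her `universal factorisations' are the cells $u$ satisfying the conclusion of (B2). One point needs care. The bound printed in \cite[Definition 8]{bae} is $k>n+1$, whereas Cheng's definition corresponds to $k>n+2$. The smaller bound does not force factorisations of $n$-cells to be unique: in a category it would make every split monomorphism universal. We use the larger bound in both conventions.

\begin{definition}[\cite{bd}]\label{coherent}
An \emph{$n$-coherent $Q$-algebra} is a $Q$-opetopic set in which
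\begin{enumerate}
\item every niche has a universal occupant;
\item composites of universal cells are universal: if a universal cell of dimension at least $2$ has universal source faces, then its target is universal.
\end{enumerate}
Write $\Coh_n\subset\OpSet$ for the subcategory of these objects and the maps preserving universal cells, and $\Coh_n(Q)$ for its fibre over $Q$. An \emph{opetopic $n$-category} is an object of $\Coh_n(I)$.
\end{definition}

\begin{definition}\label{equiv}
A map $f:(Q,X)\to(P,Y)$ in $\Coh_n$ is an \emph{equivalence} if, for every $k\geq0$, every $c\in o(Q_k)$ and every $k$-cell $\beta$ of $Y$ over the image of $c$, there are a $k$-cell $\alpha$ of $X$ over $c$ and a universal cell $1(f\alpha)\to\beta$. Write $W$ for the class of equivalences in $\Coh_n(Q)$.
\end{definition}

\subsection{Forgetting flags}

An opetopic set carries a chosen set of cells in each dimension. We need to know that these choices disappear on inverting equivalences, in a way that survives iteration.

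Call a functor $\pi:E\to D$ of $\infty$-categories a \emph{cover} if it has the following property. Given a finite poset $J$, a down-closed subset $J_0$, functors $b:J\to D$ and $x:J_0\to E$, and a transformation $\phi:b|_{J_0}\to\pi x$, there are a lift $y:J\to E$ of $b$ and a lift $y|_{J_0}\to x$ of $\phi$.

\begin{lemma}\label{cover}
\begin{enumerate}
\item Covers are closed under composition, base change and limits of towers.
\item A cover exhibits $D$ as the localisation of $E$ at the maps it inverts.
\item The forgetful functor $\Flag(V)\to\Alg(V)$ is a cover.
\end{enumerate}
\end{lemma}

\begin{proof}
i) If $\pi$ is represented by a categorical fibration, the condition is the right lifting property against the inclusions
\[J_0\times\{1\}\subset J\cup_{J_0\times\{0\}}(J_0\times\Delta^1).\]

ii) Fix $\tau:[k]\to D$ and let $L$ be the $\infty$-category of its lifts to $E$. Let $x:K\to L$ be a functor from a finite poset. Apply the definition with $J=K^\rhd\times[k]$ and $J_0=K\times[k]$, where $b$ is the projection followed by $\tau$ and $\phi$ is the identity. We obtain $y:K^\rhd\to L$ and a transformation $y|_K\to x$. So $x$ is null-homotopic in the classifying space of $L$. Every map from a sphere (possibly empty) to this space is represented, after subdivision, by a functor from a finite poset. Hence $L$ is weakly contractible.

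Let $\Fun([k],E)^\pi$ be the subcategory of $\Fun([k],E)$ of transformations inverted by $\pi$. We have shown that the map from its classifying space to $\Fun([k],D)^\simeq$ has contractible fibres. So the Rezk nerve of $E$, relative to the maps inverted by $\pi$, is the complete Segal space of $D$. By \cite[Theorem 3.8]{mg}, the completion of the Rezk nerve is the localisation.

iii) This functor is a base change of the functor which sends a surjection from a set to a space to its target. So let $b:J\to\Sp$, let $x=(T\to C)$ be a $J_0$-diagram of such surjections, and let $\phi:b|_{J_0}\to C$. For each $j$, choose a set $G_j$ of points of $b(j)$ meeting every component. Put
\[S=\coprod_{j\in J}\ \coprod_{G_j}J(j,-).\]
This is a diagram of sets surjecting onto $b$. As $J_0$ is down-closed, $S|_{J_0}$ is the coproduct of the representables $J_0(j,-)$ for $j\in J_0$ and $g\in G_j$. By the Yoneda lemma, to lift $\phi$ it suffices to lift each point $\phi(g)$ to $T(j)$ up to homotopy. This is possible since $T(j)\to C(j)$ is surjective.
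\end{proof}

\subsection{Comparison of $n$-categories}

The comparison is proved by induction, for which we must let $Q$ vary and keep track of universal cells and balanced niches.

\begin{proposition}\label{induction}
For each finite $n$ there is a functor $R:\Coh_n\to\Alg(n\Cat)$ over $\Mc$, with a natural flag $X(0)$ on $RX$, such that:
\begin{itemize}
\item[(a)] $R$ is a cover;
\item[(b)] there is a universal $1$-cell $q(x)\to y$ if and only if $q(\bar x)\simeq\bar y$ in $RX$;
\item[(c)] a punctured $1$-niche is balanced if and only if it acts on $RX$ by an equivalence;
\item[(d)] a map $(Q,X)\to(P,Y)$ over $g:Q\to P$ is an equivalence if and only if $RX\to g^*RY$ is one.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The case $n=0$.} Let $B$ be a $Q$-algebra in sets. The frames $q(x)\to y$ in which $y$ is the value of $q$ at $x$ form a sub-multicategory of $Q_B$. So there is a $Q_B^+$-algebra, the \emph{graph} of $B$, with one element in each such frame and none in the others. Iterating gives a $0$-coherent algebra $NB$.

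Conversely let $X$ be $0$-coherent. Every niche has exactly one occupant, so the targets of the $1$-cells define operations on $X(0)$. Since every $2$-niche is occupied, the occupied $1$-frames contain the identities and are closed under composition and permutation. So $X(0)$ is a $Q$-algebra, with graph $X(1)$. The same applies to $X'$, and a family of sets with at most one element each carries at most one algebra structure. Hence $X\cong NX(0)$. A function $X(0)\to Y(0)$ extends to $X\to Y$, necessarily uniquely, exactly when it is a map of algebras. Thus $RX=X(0)$ defines an equivalence of categories, and (a) and (b) hold.

For (c), condition (B1) says that $F_p$ is surjective. For the punctured $2$-niches in (B2), only (B1) is a restriction. It says that if $F_px_i'=F_px_i$ then there is a cell $1(x_i')\to x_i$, that is, $x_i'=x_i$. So (B2) says that $F_p$ is injective.

For (d), the case $k=0$ of Definition~\ref{equiv} says that $RX\to g^*RY$ is surjective. The case $k=1$, for frames $1(x)\to x'$, says that it is injective. Conversely, if it is bijective then so is the induced map on graphs, and so on in all dimensions.

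\medskip
\emph{The inductive step.} Let $n\geq1$ and $V=(n-1)\Cat$. For $k\geq2$, Definition~\ref{univ} for $X$ and $n$ in dimension $k$ coincides with the definition for $X'$ and $n-1$ in dimension $k-1$. So $X$ is $n$-coherent if and only if $X'$ is $(n-1)$-coherent and the conditions of Definition~\ref{coherent} hold for $1$-cells.

Suppose that $X'$ is $(n-1)$-coherent, and put $A=RX'$. This is a $Q^+_{X(0)}$-algebra in $V$, flagged by $X(1)$. A $1$-cell $\alpha$ is universal when all the $\gap_z\circ\alpha$ are balanced. These are punctured $1$-niches of $X'$, so (c) for $X'$ gives
\begin{equation}\label{univrep}
\alpha\mbox{ is universal}\iff\bar\alpha\mbox{ is representing.}
\end{equation}
By (b) for $X'$, there is a universal $2$-cell $t(\alpha_1,\ldots,\alpha_m)\to\gamma$ if and only if $t(\bar\alpha_1,\ldots,\bar\alpha_m)\simeq\bar\gamma$. Every element of $A$ is equivalent to some $\bar\alpha$. So the conditions on $1$-cells say that every niche has a representing element, and that representing elements are closed under the operations. By Proposition~\ref{rep} i), this holds exactly when $A$ is representable. Likewise, a map preserves universal $1$-cells exactly when it preserves representing elements. Therefore
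\[\Coh_n\simeq\Rep(V)\times_{\Alg(V)}\Coh_{n-1},\]
where $\Rep(V)\to\Alg(V)$ sends $(Q,S,A)$ to $(Q_S^+,A)$. Define $R$ to be the composite
\[\Coh_n\lra\Rep(V)\stackrel{\Gamma^{-1}}{\lra}\Flag(n\Cat)\lra\Alg(n\Cat).\]
Thus $RX$ is flagged by $X(0)$, and $\Gamma(RX,X(0))\simeq RX'$.

The first functor is a base change of a cover and the last is a cover, which gives (a). Statement (b) follows from (\ref{univrep}) and Proposition~\ref{rep} i).

For (c), by (b) and surjectivity of the flag, (B1) says that $F_p$ is essentially surjective. Let $u$ be a universal cell extending $p$, with $i$th face $x_i$. By (c) for $X'$, the punctured niche $u\circ_i\gap_{x_i'}$ is balanced if and only if $\bar u\circ_i-$ is an equivalence. By Proposition~\ref{rep} ii), this means that $F_p$ is an equivalence on the hom from $\bar x_i'$ to $\bar x_i$. Every possible face $x_i$ occurs in some such $u$. So (B2) says that $F_p$ is an equivalence on all homs.

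For (d), the case $k=0$ of Definition~\ref{equiv} says, by (b), that $RX\to g^*RY$ is essentially surjective. The cases $k\geq1$ say that $X'\to Y'$ is an equivalence. By (d) for this map and Proposition~\ref{rep} i), this means that the induced maps on the homs from $q(\bar x)$ to $\bar y$ are equivalences. Taking $q=1$ shows that these are all the homs.
\end{proof}

\begin{theorem}\label{main}
For every multicategory $Q$ and every finite $n\geq0$, the functor $R$ induces an equivalence
\[\Coh_n(Q)[W^{-1}]\simeq\Alg_Q(n\Cat).\]
\end{theorem}

\begin{proof}
By (a) and base change, $\Coh_n(Q)\to\Alg_Q(n\Cat)$ is a cover. By (d), it inverts exactly the maps in $W$. Now apply Lemma~\ref{cover} ii).
\end{proof}

\section{The theory of opetopic $\omega$-categories}\label{omega}

In this section we remove the bound on the dimension. On both sides of the comparison, the basic notion is now defined by coinduction.

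\subsection{Weak $\omega$-categories}

Let $\Theta$ be the union of the categories $\Delta^n$, consisting of the sequences of objects of $\Delta$ which are eventually $[0]$. An \emph{$(\infty,\infty)$-category} is a presheaf on $\Theta$ whose restriction to each $\Delta^n$ is an $(\infty,n)$-category. Under the isomorphism $\Delta\times\Theta\cong\Theta$, the $\infty$-category of these is fixed by $\Cat(-)$.

A class $E$ of morphisms, of $C$ and its iterated homs, is \emph{reversible} if for each $f:x\to y$ in $E$ there are a morphism $g:y\to x$ and members $1_x\to gf$ and $fg\to1_y$ of $E$. We call $C$ \emph{coinductively complete} if every member of every reversible class is an equivalence. Write $\omega\Cat$ for the full subcategory of such $C$. The following facts are essentially in \cite{orw}; we include short proofs.

\begin{lemma}\label{omegacat}
\begin{enumerate}
\item $\Cat(\omega\Cat)=\omega\Cat$.
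\item $\omega\Cat$ is closed under limits and $\omega_1$-filtered colimits of presheaves, and is presentable.
\item A map in $\omega\Cat$ which is essentially surjective, and essentially surjective on all iterated homs, is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
i) If $C$ is coinductively complete then so are its homs. Conversely, suppose that its homs are, and let $E$ be reversible. The members of $E$ inside each hom form a reversible class, so they are equivalences. The remaining members then have inverses in $C_*$.

ii) The conditions defining $(\infty,n)$-categories involve only finite limits, so they are stable under limits and filtered colimits. Maps preserve reversible classes, and a morphism in a limit is an equivalence if its projections are. This deals with limits. A member of a reversible class is witnessed by countably many choices, each involving finitely many earlier ones. In an $\omega_1$-filtered colimit these lift one at a time to stages of the diagram, and hence all lift to a common stage. There they form a reversible class, so they are equivalences. Presentability follows from the reflection theorem \cite{rs}: a full subcategory of a presentable $\infty$-category is presentable if it is closed under limits and $\kappa$-filtered colimits for some regular $\kappa$.

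iii) Let $F:C\to D$ be such a map, and let $E$ be the class of morphisms it sends to equivalences. For $f\in E$, lift an inverse of $Ff$ to a morphism $g$, and then lift the equivalences $1\to F(gf)$ and $F(fg)\to1$. This shows that $E$ is reversible, so $F$ reflects equivalences. Hence the map induced by $|F|$ on paths from $x$ to $y$ is a base change of $|C(x,y)|\to|D(Fx,Fy)|$. The hypothesis passes to homs, so induction on $j$ shows that $|F|$ is $j$-connected for every $j$. Thus $F$ is an equivalence on the spaces of objects of $C$ and all its iterated homs. By the Segal conditions it is an equivalence.
\end{proof}

\subsection{Universality}

Condition (B2) becomes harder to satisfy as the class of universal cells grows, so it cannot be used coinductively. We therefore ask for one universal cell for each face.

\begin{definition}
Let $U$ be a class of cells of positive dimension in $X$, and $\cB$ a class of punctured niches. The pair $(U,\cB)$ is \emph{consistent} if
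\begin{itemize}
\item[(C0)] for $\alpha\in U$, every $\gap_z\circ\alpha$ lies in $\cB$;
\item[(C1)] for $p\in\cB$, every possible target is the target of a member of $U$ extending $p$;
\item[(C2)] for $p\in\cB$, every possible face is the $i$th face of some $u\in U$ extending $p$ for which every $u\circ_i\gap_{x_i'}$ lies in $\cB$.
\end{itemize}
A union of consistent pairs is consistent, so there is a largest one. Its members are called \emph{universal} and \emph{balanced}. With these meanings, Definitions~\ref{coherent} and~\ref{equiv} define $\Coh_\omega$ and its equivalences.
\end{definition}

\subsection{Comparison of $\omega$-categories}

By Lemma~\ref{omegacat} i), we can apply $\Gamma$ to a flagged algebra in $\omega\Cat$, choose a flag on the result, and continue indefinitely. Call the outcome a \emph{tower}: a sequence of flagged algebras $(Q_k,B_k,X(k))$ with equivalences
\[(Q_{k+1},B_{k+1})\simeq\Gamma(B_k,X(k)).\]
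Towers form an $\infty$-category $\cT$, the limit of a sequence of base changes of $\Flag(\omega\Cat)\to\Alg(\omega\Cat)$. So by Lemma~\ref{cover} the functor
\[\cT\lra\Alg(\omega\Cat),\qquad (Q_k,B_k,X(k))_k\longmapsto(Q_0,B_0)\]
is a cover. Keeping only the flags gives a functor $\cT\to\OpSet$. By Proposition~\ref{rep} i), the values of $B_k$ are, up to equivalence, the $k$-fold iterated homs of the values of $B_0$.

\begin{proposition}\label{fixed}
Let $K$ be $[0]$ or $[1]$, and let $X:K\to\OpSet$. Suppose that each value of $X$ is given a consistent pair $(U,\cB)$ and a class $U^0\subset U$. Suppose that both conditions of Definition~\ref{coherent} hold with `universal' read as `in $U^0$', and that $U^0$ is preserved by the map in $X$ when $K=[1]$. Then the space of lifts of $X$ to $\cT$ in which all members of $\cB$ act by equivalences is contractible.
\end{proposition}

The proof is in Appendix~\ref{apb}. Informally, Proposition~\ref{rep} builds $B_k$ from $B_{k+1}$, so a tower over $X$ is a fixed point of an endofunctor. A fixed point exists because the endofunctor has an initial algebra, and it is unique by Lemma~\ref{omegacat} iii).

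\begin{theorem}\label{mainomega}
The functor $\cT\to\OpSet$ induces an equivalence $\cT\simeq\Coh_\omega$, under which a cell $\alpha$ is universal if and only if $\bar\alpha$ is an equivalence. For every multicategory $Q$,
\[\Coh_\omega(Q)[W^{-1}]\simeq\Alg_Q(\omega\Cat).\]
\end{theorem}

\begin{proof}
Let $T$ be a tower over $X$. Let $U_T$ consist of the cells $\alpha$ for which $\bar\alpha$ is an equivalence, and let $\cB_T$ consist of the punctured niches which act by equivalences. Since the flags are surjective, Proposition~\ref{rep} i) shows that $U_T$ satisfies both conditions of Definition~\ref{coherent}, and that (C0) and (C1) hold for $(U_T,\cB_T)$. Condition (C2) follows from Proposition~\ref{rep} ii). So this pair is consistent, and is contained in the largest consistent pair $(U,\cB)$.

Apply Proposition~\ref{fixed} to $(U,\cB)$ with $U^0=U_T$. We obtain a tower $T'$ over $X$ in which all members of $\cB$ act by equivalences. Applying it to $(U_T,\cB_T)$ with $U^0=U_T$ shows that $T'\simeq T$ over $X$. Hence $\cB=\cB_T$. By (C0), $\bar\alpha$ is then representing for all $\alpha\in U$, so $U=U_T$. Thus $X$ is $\omega$-coherent. Maps of towers preserve equivalences, so we have a functor $\cT\to\Coh_\omega$.

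Now let $X:K\to\Coh_\omega$, with $K=[0]$ or $[1]$. We have just seen that the balanced niches act by equivalences in any lift of $X$. So Proposition~\ref{fixed}, with $U^0=U$, shows that the space of all lifts is contractible. Thus $\cT\to\Coh_\omega$ is an equivalence on spaces of objects and of arrows, and so is an equivalence.

It follows that $\Coh_\omega(Q)\to\Alg_Q(\omega\Cat)$ is a cover. A map lies in $W$ exactly when it is essentially surjective on every value of every $B_k$. By Lemma~\ref{omegacat} iii), this holds exactly when it is an equivalence on $B_0$. We conclude by Lemma~\ref{cover} ii).
\end{proof}

The new definition extends the old one. If $X$ is $n$-coherent, then $RX,RX',\ldots$, continued by taking graphs, form a tower over $X$. So $X$ is $\omega$-coherent, and by (\ref{univrep}) the two notions of universal cell agree.

\section{Comparisons of definitions}\label{cors}

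Throughout this section $0\leq n\leq\omega$. Since $\Alg_I(V)\simeq V$, we have the comparison we set out to make.

\begin{corollary}
Opetopic $n$-categories model $n\Cat$. This holds for the original opetopes of Baez and Dolan, and for the opetopes of Cheng, Hermida--Makkai--Power and Leinster.
\end{corollary}

In the same way, the associative operad gives monoidal $n$-categories. The terminal multicategory is not tidy, but the original convention applies to it: the `stable $n$-categories' of Baez and Dolan model symmetric monoidal $n$-categories.

Next we apply the theorems to a slice.

\begin{corollary}
For every $Q$, the $n$-coherent $Q^+$-algebras model $\Alg_{\Op_{o(Q)}}(n\Cat)_{/Q}$, that is, the $\infty$-operads enriched in $n$-categories which lie over $Q$ and have the same set of objects.
\end{corollary}

\begin{proof}
Apply (\ref{over}) to $\Theta^{\op}$-diagrams, noting that a coproduct of presheaves lies in $n\Cat$ if and only if each summand does.
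\end{proof}

For $n=0$ and $Q$ tidy, this says that $Q^+$-algebras in sets are Leinster's operads for the monad $\zeta(Q)$. That is Cheng's isomorphism $\zeta(Q^+)\cong\zeta(Q)'$, read on algebras.

Finally we impose invertibility.

\begin{corollary}
For finite $m$, the opetopic $\omega$-categories in which all cells of dimension greater than $m$ are universal model $(\infty,m)$-categories. The opetopic $n$-categories in which all cells of positive dimension are universal model homotopy $n$-types if $n$ is finite, and all homotopy types if $n=\omega$.
\end{corollary}

\begin{proof}
In the tower over $X$, the $(k+1)$-cells meet every equivalence class of morphisms in the values of $B_k$, and the universal ones give the equivalences. So all cells above dimension $m$ are universal if and only if all morphisms of $B_0$ above dimension $m$ are equivalences. Every $(\infty,m)$-category is coinductively complete, by descending induction on the dimension of a member of a reversible class. The results follow by base change of the covers along the relevant full subcategories.
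\end{proof}

\appendix

\section{Proof of Proposition~\ref{rep}}\label{apa}

We first embed $\Flag(\Cat(V))$ in $\Sl(V)$ as a subcategory, and then identify this subcategory with $\Rep(V)$.

\medskip\noindent\emph{The embedding.}
Straightening identifies $Q$-algebras in $\Cat_\infty$ with maps of $\infty$-operads $\cO\to Q^\otimes$ which are cocartesian fibrations, the morphisms being the maps that preserve cocartesian edges \cite[2.1.2.12 and \S2.4.2]{ha}. This is natural in $Q$ \cite[Appendix A]{ghn}. So, by Proposition~\ref{slice}, flagged algebras in $\Cat_\infty$ form a subcategory of $\Sl(\Sp)$.

Now take $\Theta^{\op}$-diagrams in which $(Q,S)$ is constant. Such diagrams in $\Sl(\Sp)$ with values in $V$ are the objects of $\Sl(V)$. By Lemma~\ref{diagrams}, such diagrams of flagged algebras in $\Cat_\infty$ with homs in $V$ are the objects of $\Flag(\Cat(V))$. Indeed, a constant flag is determined by its value at $*$, and its surjectivity at each $\theta$ is the essential surjectivity required in that lemma.

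In the cocartesian fibration classified by $B_\theta$, the space of operations from $x$ to $y$ over $q$ is $\Map_{B_\theta(c)}(q(\bar x),\bar y)$. So the values of the associated algebra $A$ are the homs of $B$, and the two conditions involving $V$ agree. We obtain the inclusion $\Gamma$ of a subcategory of $\Sl(V)$. An object $A$, given by $\cO_\theta\to Q^\otimes$, lies in this subcategory if and only if
\begin{itemize}
\item each $\cO_\theta\to Q^\otimes$ is a cocartesian fibration,
\item $S$ surjects onto the objects of each fibre $(\cO_\theta)_c$, and
\item the transition maps $\cO_\theta\to\cO_{\theta'}$ preserve cocartesian edges.
\end{itemize}
A map between such objects lies in it if and only if it preserves cocartesian edges for each $\theta$.

\medskip\noindent\emph{Objects in the image.}
Let $A=\Gamma(B,S)$. In a cocartesian fibration, the composite of operations $v:q(\bar y)\to\bar z$ and $w:q'(\bar x)\to\bar y_i$ is
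\[v\circ q(\bar y_1,\ldots,w,\ldots,\bar y_r).\]
Equivalences in $V$ are detected at each $\theta$, so this formula proves ii) for any equivalence $u$. It also shows that $-\circ u$ is precomposition with the morphism $u$ of $B(c)$. So equivalences are representing. Conversely, a representing element is an equivalence, by the Yoneda lemma in $B_*(c)$ and surjectivity of the flag. Equivalences exist in every niche, are closed under the operations, and are preserved by maps of algebras. This proves i), and shows that $\Gamma$ lands in $\Rep(V)$.

\medskip\noindent\emph{Representable objects are in the image.}
Let $A$ be representable, and choose a family of elements as in the definition. Fix $\theta$, and represent $\cO=\cO_\theta\to Q^\otimes$ by a categorical fibration. Let $\cO'\subset\cO$ be the full subcategory of objects which are equivalent, in their own fibre, to a list of elements of $S$.

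A morphism $a$ of $Q^\otimes$ consists of a map of finite pointed sets and one arrow $q_j$ of $Q$ for each entry of its target. Let $x$ and $y$ be lists over its source and target, and let $x^j$ be the sublist of $x$ sent to $j$. The axioms for an $\infty$-operad give
\[\Map^a_{\cO}(x,y)\simeq\prod_jA(q_j(x^j)\to y_j)(\theta).\]
Given $x$, choose a member $u_j$ of the family in each niche $q_j(x^j)$, and let $y_j$ be its target. The images of the $u_j$ at $\theta$ form an edge $x\to y$ over $a$. Since they are representing, composition with this edge is an equivalence
\[\Map^{\mathrm{id}}_{\cO}(y,z)\lra\Map^a_{\cO}(x,z)\]
for every list $z$. So the edge is locally cocartesian for $\cO'\to Q^\otimes$.

The composite of two such edges is again made of members of the family, so it is again locally cocartesian. Locally cocartesian lifts are unique up to equivalence, so all composites of locally cocartesian edges are locally cocartesian. By the dual of \cite[Proposition 2.4.2.8]{htt}, $\cO'\to Q^\otimes$ is a cocartesian fibration.

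Next we show that $\cO'=\cO$. By Proposition~\ref{slice}, any object $w$ of $\cO$ receives an equivalence from a list $x$, lying over some isomorphism $a$. A cocartesian lift $x\to y$ of $a$ in $\cO'$ is also an equivalence. So $w$ is equivalent to $y$ in its fibre. This proves the first two conditions.

Finally, choose any one representing element in each niche. The argument above shows that the edges built from these are cocartesian, and every cocartesian edge is equivalent to one of them. So a map preserves cocartesian edges as soon as it sends these particular edges to cocartesian edges. The transition maps do so, because the elements are chosen at the initial object $*$ of $\Theta^{\op}$. Thus $A$ is in the image of $\Gamma$. A map as in iii) also does so, for every $\theta$, and is therefore in the image too. This proves iii), and shows that the image of $\Gamma$ is $\Rep(V)$.\hfill$\Box$

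\section{Proof of Proposition~\ref{fixed}}\label{apb}

Put $V=\omega\Cat$. For $k\geq0$ let $\mathcal{P}_k$ be the $\infty$-category of $K$-diagrams $B$ in $\Alg(V)$ lying over $Q_k$, equipped with a natural map $X(k)\to\coprod|B(c)|$ over $o(Q_k)$. This map need not be surjective. Let $\cN_k\subset\mathcal{P}_k$ be the full subcategory defined by the following conditions, imposed at each object of $K$:
\begin{itemize}
\item[(P1)] every punctured $(k+1)$-niche in $\cB$ acts by an equivalence;
\item[(P2)] if $k\geq1$, and $t(\alpha_1,\ldots,\alpha_m)$ is a $(k+1)$-niche with all $\alpha_j\in U^0$, then the element $t(\bar\alpha_1,\ldots,\bar\alpha_m)$ is representing.
\end{itemize}
By (C0), condition (P1) implies that $\bar\alpha$ is representing for every $k$-cell $\alpha\in U$.

By Lemma~\ref{omegacat} ii) and the reflection theorem, algebras in $V$ for a fixed multicategory form a presentable $\infty$-category. We obtain $\mathcal{P}_k$ from these by passing to under-categories and, when $K=[1]$, to a comma category along restriction. So it is presentable, with limits and $\omega_1$-filtered colimits computed on values. Both (P1) and (P2) say that certain natural maps between values are equivalences. So $\cN_k$ is closed under these limits and colimits, and is presentable too.

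\medskip\noindent\emph{The endofunctor.}
Let $A\in\cN_{k+1}$. The elements in (P2) are representing and closed under the operations, and there is one in every niche because every niche has an occupant in $U^0$. So $A$ is representable. These elements are preserved by the map in the diagram $A$, and by morphisms of $\cN_{k+1}$. So by Proposition~\ref{rep} iii) all these maps lie in $\Rep(V)$. Applying $\Gamma^{-1}$ gives, functorially, a diagram $HA$ of $Q_k$-algebras flagged by $X(k)$.

We claim that $HA\in\cN_k$. If $u:q(x)\to y$ is a $(k+1)$-cell in $U$, then $\bar u$ is representing, so it gives an equivalence $q(\bar x)\simeq\bar y$ in $HA$. Let $p\in\cB$ be a punctured $(k+1)$-niche. By (C1), $F_p$ is essentially surjective. By (C2), condition (P1) for $A$, and Proposition~\ref{rep} ii), it is an equivalence on all homs. This proves (P1) for $HA$. For (P2), the niche $t(\alpha_1,\ldots,\alpha_m)$ has an occupant in $U^0$, whose target $\gamma$ also lies in $U^0$. Then $t(\bar\alpha_1,\ldots,\bar\alpha_m)\simeq\bar\gamma$, and $\bar\gamma$ is representing by (P1) for $HA$.

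The functor $H:\cN_{k+1}\to\cN_k$ preserves $\omega_1$-filtered colimits. Indeed, the map $\mathrm{colim}\,HA^j\to H(\mathrm{colim}\,A^j)$ is compatible with the flags, which are surjective on both sides. On the hom from $\bar x$ to $\bar y$ it is the equivalence
\[\mathrm{colim}\,\bigl(A^j(1(x)\to y)\bigr)\simeq(\mathrm{colim}\,A^j)(1(x)\to y).\]
We thus have an accessible endofunctor of the presentable $\infty$-category $\cN=\prod_k\cN_k$, given by $(HB)_k=HB_{k+1}$.

\medskip\noindent\emph{Fixed points are lifts.}
A fixed point is an object $B\in\cN$ with an equivalence $HB\to B$. By Proposition~\ref{rep}, this is the same as a lift of $X$ to $\cT$ in which every $B_k$ satisfies (P1) and (P2). In a lift, (P2) follows from (P1) by the argument just given. So the space we wish to contract is the core of the $\infty$-category $\mathrm{Fix}(H)$ of fixed points.

A morphism of fixed points is compatible with the flags, so it is essentially surjective on every value of every $B_k$. The iterated homs of the values of $B_k$ are values of later terms. So by Lemma~\ref{omegacat} iii) the morphism is an equivalence. Thus $\mathrm{Fix}(H)$ is an $\infty$-groupoid.

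\medskip\noindent\emph{An initial fixed point.}
The $\infty$-category of $H$-algebras, that is, of maps $a:HB\to B$, is a pullback of accessible functors, so it is accessible \cite[Proposition 5.4.6.6]{htt}. It is therefore locally small and has a small weakly initial set. It is also complete, since the forgetful functor to $\cN$ creates limits. These three properties imply that it has an initial object $(B,a)$ \cite[Proposition 2.3.2]{nrs}.

Lambek's argument now applies. Let $i:(B,a)\to(HB,Ha)$ be the map given by initiality. Then $ai\simeq1$, again by initiality, and $ia\simeq Ha\circ Hi\simeq1$. So $(B,a)$ lies in the full subcategory $\mathrm{Fix}(H)$, and is initial there. An $\infty$-groupoid with an initial object is contractible.\hfill$\Box$

\end{document}
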